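\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\G}{\mathcal G}
\newcommand{\dd}{\mathfrak d}

\title{\textbf{Robust transitivity without domination for volume-preserving flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\ge5$, and for every small $\alpha>0$, we construct a divergence-free $C^{1+\alpha}$ vector field whose linear Poincar\'e flow has no dominated splitting, and all of whose $C^{1+\alpha}$-small divergence-free perturbations are ergodic. Thus robust transitivity, which forces domination in the $C^1$-topology, does not force it in these H\"older topologies. The same holds for diffeomorphisms of $\mathbb T^d$, $d\ge4$.
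\end{abstract}

\emph{keywords:} Volume-preserving flows; Robust transitivity; Stable ergodicity; Dominated splitting; H\"older topology.

\section{Introduction and statement of the results}

A system that stays transitive under all $C^1$-small perturbations must have a dominated splitting. For diffeomorphisms this is due to Ma\~n\'e~\cite{M} on surfaces, to D\'\i az, Pujals and Ures~\cite{DPU} in dimension three, and to Bonatti, D\'\i az and Pujals~\cite{BDP} in general. For flows it is due to Doering~\cite{D}, Vivier~\cite{V}, and Bonatti, Gourmelon and Vivier~\cite{BGV}. Arbieto and Matheus~\cite{AM} treated conservative diffeomorphisms and three-dimensional conservative flows. Bessa and Rocha~\cite{BR} proved, in higher dimensions, that a $C^1$-robustly transitive divergence-free field has no singularities, and that its linear Poincar\'e flow is dominated if the field is $C^4$. A converse for diffeomorphisms, the $C^1$-density of stable ergodicity under domination, has been announced by J.~Rodriguez Hertz~\cite{RH}.

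The proofs of these necessary conditions use perturbations that are small only in the $C^1$ norm. It is natural to ask whether domination is needed for robustness in a finer topology; see Tahzibi~\cite[Question 2]{T}. The topology does matter for non-invertible maps~\cite{IP}, and it is used in an essential way by Tsujii and Zhang~\cite{TZ} for time-one maps of Anosov flows, which are dominated. Here we show that domination is not needed in the $C^{1+\alpha}$-topology, for small $\alpha$.

Let $M$ be a closed manifold with a smooth volume $\mu$. We write $\mathfrak X^{1+\alpha}_\mu(M)$ for the Banach space of divergence-free vector fields with $\alpha$-H\"older derivative, with the $C^{1+\alpha}$ norm. The \emph{linear Poincar\'e flow} $P_X^t$ of a non-singular field $X$ is the flow induced by $DX^t$ on $TM/\R X$. A non-trivial invariant splitting $N^1\oplus N^2$ of constant dimensions is \emph{dominated} if for some $t>0$ one has $\|P^t_X|_{N^1_p}\|\,\|(P^t_X|_{N^2_p})^{-1}\|\le\frac12$ at every $p$.

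\begin{theorem}\label{T1}
For every $n\ge5$ there are a closed connected $n$-manifold $M$, a smooth volume $\mu$ and $\alpha_0>0$ with the following property. For every $\alpha\in(0,\alpha_0)$ there is a non-singular $X\in\mathfrak X^{1+\alpha}_\mu(M)$ such that
\begin{enumerate}
\item the linear Poincar\'e flow of $X$ has no dominated splitting over $M$;
\item every $Y$ in a neighbourhood of $X$ in $\mathfrak X^{1+\alpha}_\mu(M)$ is ergodic, and hence transitive.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
For every $d\ge4$ and every small $\alpha>0$ there is a volume-preserving $C^{1+\alpha}$ diffeomorphism $f$ of $\mathbb T^d$ with no dominated splitting, such that every volume-preserving diffeomorphism $C^{1+\alpha}$-close to $f$ is ergodic.
\end{theorem}

\begin{corollary}
If $X$ is as in Theorem~\ref{T1}, then $X+Z$ is ergodic for every divergence-free $Z$ that is small enough in the $C^2$ norm.
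\end{corollary}

These results fall short of the smooth case. The field $X$ is $C^\infty$ off a solenoid $K$, but it is not $C^2$, and the proof uses its roughness along $K$. We do not decide whether a smooth, $C^r$-robustly transitive field must be dominated. Nor do we claim that the absence of domination persists near $X$.

On $K$ the linear Poincar\'e flow is the identity. At distance $\rho$ from $K$ one direction is contracted at a rate of order $\rho^\alpha$. A small perturbation could cancel such a weak contraction. But the strands of $K$ span all directions at all scales, so a perturbation that changes the derivative along an orbit near $K$ also moves that orbit away from $K$. There the orbit gains more contraction than it has lost.

The construction combines Katok's slow-down~\cite{K} with nested periodic tubes as in Bowen and Franks~\cite{BF}. We measure hyperbolicity by a quadratic form, following Lewowicz~\cite{L}, and we use the stopping-time argument of John, Nirenberg and Str\"omberg~\cite{JN,S}. The global argument follows Bonatti and Viana~\cite{BV} and Tahzibi~\cite{T}, and ends with the criterion of~\cite{RRTU}.

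In Section~\ref{tour} we state two propositions and deduce the theorems from them. Section~\ref{field} constructs the vector field. Section~\ref{rigid} contains the lemmas on orbits that stay near $K$, and Section~\ref{cones} proves the second proposition.

\section{An outline of the proofs of the theorems}\label{tour}

Put $d=n-1\ge4$. The first coordinate of $y\in\R^d$ is called $x$. Tangent vectors are written $v=(\xi,\eta)\in\R\times\R^{d-1}$, and
$$Q(v)=|\eta|^2-\xi^2 .$$

A totally real number field of degree $d$ has a unit with exactly one conjugate inside the unit circle. A high even power of it gives a lattice $\Gamma\subset\R^d$ and a matrix $A=e^H$ with $A\Gamma=\Gamma$, where
$$H=\operatorname{diag}(-\lambda,\lambda_1,\dots,\lambda_{d-1}),\qquad \lambda=\textstyle\sum\lambda_i,\qquad e^{\lambda_i}\ge3 .$$
The $x$-axis is dense in $\mathbb T^d=\R^d/\Gamma$, and $A$ has a fixed point $p_0\ne0$. Below we replace $\Gamma$ by a large multiple of itself.

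Let $M$ be the quotient of $\R\times\R^d$ by the maps $(t,y)\mapsto(t+1,y)$ and $(t,y)\mapsto(t,y+e^{tH}h)$, $h\in\Gamma$, with the volume $dt\,dy$. The field $\partial_t+Hy$ descends to the suspension of $A$. We change it near the closed orbit $y=0$. The symbol $D$ denotes derivatives in $y$.

\begin{proposition}\label{P1}
There are $R\ge2$ and $C_0$, depending only on $H$, such that for every small $\alpha>0$ there is a divergence-free $C^{1+\alpha}$ field $X=\partial_t+V(t,y)$ with the following properties. One has $|DV|\le C_0$, and $V=Hy$ at distance more than $R$ from the closed orbit. Moreover $DV=0$ on a non-empty compact invariant set $K$.
\end{proposition}

A point at distance more than $R$ from the closed orbit, measured in its fibre, is called \emph{outer}.

If $Y$ is $C^{1+\alpha}$-close to $X$, then after division by $dt(Y)$ its orbits solve
\begin{equation}\label{eq}
\dot y=V(t,y)+e(t,y),\qquad \sup_t\|e(t,\cdot)\|_{C^{1+\alpha}}\le\varepsilon ,
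\end{equation}
with $\varepsilon$ small and $e$ of period $1$ in $t$. Let $f$ be the time-one map of $X$ on $\mathbb T^d$. A diffeomorphism close to $f$ has the form $(\mathrm{id}+e)\circ f$ with $\|e\|_{C^{1+\alpha}}\le\varepsilon$. We regard it as the case of~\eqref{eq} in which $e$ acts by a jump at each integer time.

In both cases let $g$ be the time-one map of~\eqref{eq}. It is a $C^{1+\alpha}$ diffeomorphism and, for conservative perturbations, it preserves a probability $m$ with nearly constant $C^{1+\alpha}$ density. Let $p_g$ be the continuation of $p_0$.

\begin{proposition}\label{P2}
If $\alpha$ is small, and then $\varepsilon$ is small, the following holds for conservative perturbations.
\begin{enumerate}
\item[(a)] Let $v(t)$ solve the linearization of~\eqref{eq} along an orbit that is outer at times $t<t'$. If $Q(v(t))\ge0$, then $|\xi(t')|\le\frac32|\eta(t')|$.
\item[(b)] For almost every $p$, and for $p=p_g$, the Pesin stable manifold $W^s(p)$ contains an arc whose backward iterates, lifted to $\R^d$, have unbounded diameter. For all large backward iterates, the tangent vectors at outer points satisfy $|\eta|\le\frac32|\xi|$.
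\end{enumerate}
\end{proposition}

Let us deduce the theorems. On $K$, both $Df$ and the linear Poincar\'e flow are the identity in the coordinates $y$. So there is no dominated splitting. It remains to prove that $g$ is ergodic.

We use Theorem A of~\cite{RRTU}. Let $g$ be a $C^{1+\alpha}$ diffeomorphism preserving a smooth measure, with a hyperbolic fixed point $p_g$. Let $\Lambda^s$ be the set of regular points $p$ such that $W^s(p)$ meets $W^u(p_g)$ transversally somewhere, and define $\Lambda^u$ symmetrically. The theorem says that if both sets have positive measure, then they agree modulo zero and $g$ is ergodic on them. (By~\cite{DM} our density can be made constant by a change of coordinates.) We show that $m(\Lambda^s)=1$ and $m(\Lambda^u)>0$.

There is a ball $U$ about $0$, of radius $O(R)$, such that orbits starting outside $U$ are outer for $0\le t\le1$. Outside $U$ the map $g$ is $C^1$-close to $A$. Use the norm $\|v\|=\max(|\eta|,|\xi|/2)$. Everywhere, the lift of $g$ satisfies $|g-A|=O(R)$ and $\|Dg^{\pm1}\|\le C_1$, with constants that do not change when $\Gamma$ is dilated. Outside $U$, the derivative $Dg$ sends the cone $\mathcal C=\{|\xi|\le2|\eta|\}$ into $\{|\xi|\le|\eta|/2\}$, and at least doubles the norm of its vectors.

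Fix $\theta<1/3$ with $(2C_1)^{2\theta}\le3/2$. Choose $r$, proportional to the size of $\Gamma$, so that the ball $U'=B(0,4r)$ has measure less than $\theta/2$ and is far from $p_0$. Then dilate $\Gamma$ until $R\ll r$. A \emph{plate} is a graph of slope at most $1/2$ over an $\eta$-ball of radius $r$, disjoint from $U$. The manifold $W^u(p_g)$ contains a plate.

\medskip
\emph{Unstable manifolds.} Let $\mathcal Y$ be the set of $p$ such that, for every $k\ge1$, at most $\theta k$ of the points $p,g^{-1}p,\dots,g^{-k+1}p$ lie in $U'$. The maximal ergodic theorem gives $m(\mathcal Y)>0$. For $p\in\mathcal Y$ put $\kappa_i=2$ if $g^{-i}p\notin U'$ and $\kappa_i=1/C_1$ otherwise. Then $\kappa_1\cdots\kappa_k\ge(4/3)^k$.

Push forward to $p$ the hyperplane $\xi=0$ from points $g^{-k}p\notin U'$, and let $F$ be a limit as $k\to\infty$. By~(a), $Dg^{-k}F\subset\{|\xi|\le\frac32|\eta|\}$ whenever $g^{-k}p\notin U'$. So $F$ is contracted exponentially in the past. For almost every $p\in\mathcal Y$ it is therefore the unstable space.

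There are arbitrarily large $k$ with $g^{-k}p$ outside $U'$ and in a fixed Pesin block. For such $k$, the ball of radius $r/(\kappa_1\cdots\kappa_k)$ in $W^u(g^{-k}p)$ is tangent to $\mathcal C$. By~(a), its iterates are tangent to $\mathcal C$ at all points outside $U$. By induction, its image at $g^{-i}p$ contains the intrinsic ball of radius $r/(\kappa_1\cdots\kappa_i)$. Taking $i=0$, we find a plate in $W^u(p)$.

\medskip
\emph{Stable manifolds.} Take an arc given by~(b). The $\eta$-differences between its lifted points satisfy $\eta_{k+1}=A\eta_k+O(R)$, and are bounded as $k\to+\infty$. Hence they are $O(R)$ for all $k\in\mathbb Z$. So the backward iterates of the arc follow, within distance $O(R)\ll r$, arbitrarily long segments parallel to the $x$-axis. Since this axis is dense, some iterate crosses any given plate. The crossing is transverse, by the last statement of~(b).

Applied to typical $p$ and to the plate in $W^u(p_g)$, this gives $m(\Lambda^s)=1$. Applied to $p_g$ and to the plates found above, it gives $\mathcal Y\subset\Lambda^u$ modulo zero. This proves Theorems~\ref{T1} and~\ref{T2}.

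\section{The vector field}\label{field}

Write $y=(x,u,z)\in\R\times\R^{d-3}\times\R^2$ and $H_0=\operatorname{diag}(-1,\frac1{d-3}I,0)$. Let $\mathcal H$ be the convex set of matrices $\operatorname{diag}(-1,S)$ with $S\ge0$ diagonal of trace one. It contains $H_0$ and $H/\lambda$.

\subsection{The strands}

For $0<\kappa\le1$ put
$$\gamma(\theta)=\tfrac1{2\sqrt d}\big(\kappa\cos6\pi\theta,\ \kappa\cos8\pi\theta,\dots,\kappa\cos2\pi d\theta,\ \cos2\pi\theta,\ \sin4\pi\theta\big).$$
Let $N>2d$ be odd. The \emph{strands} are the curves $\gamma_i(\tau)=\gamma((\tau+i)/N)$, for $i$ modulo $N$. Let $\omega_i$ be the $z$-component of $\dot\gamma_i$, viewed as a vector of $\R^d$. It never vanishes.

The $d$ frequencies are distinct and smaller than $N/2$. Hence, for all $\tau$,
\begin{equation}\label{orth}
\sum\gamma_i=0,\qquad\sum\omega_i=0,\qquad\sum\gamma_i\otimes\omega_i=0,\qquad\sum|\omega_i|^2=\Omega,
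\end{equation}
where $\Omega$ is a constant. Also $\sum\gamma_i\otimes\gamma_i$ is a constant positive definite matrix, so the differences $\gamma_i-\gamma_0$ span $\R^d$ uniformly in $\tau$.

The $z$-projection of $\gamma$ is a figure eight. Its only double point is transverse and has parameter difference $1/2$. Since $N$ is odd,
\begin{equation}\label{sep}
|\dot\gamma_i|\le c_1/N,\qquad|\gamma_i-\gamma_j|\ge c_2/N=:10\sigma\quad(i\ne j),
\end{equation}
with $c_1,c_2$ depending only on $d$. We fix $N$ large in terms of $c_1$ and $c_2$.

\subsection{One level}

For $p\in\R^d$ there is a smooth divergence-free field $\Theta_p$, linear in $p$, with the following properties. It is supported in $B(0,3\sigma)$, it equals $p$ on $B(0,\sigma)$, and its $z$-component is $bp^z$ for a function $b$ with $|b|\le1$.

Indeed, take bump functions $b_0(x)$ and $b_1(u,z)$, bounded by one in modulus and equal to one up to radius $\sigma$, with $\int b_0=0$. If $p$ has no $x$-component, use
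$$b_0b_1\,p-\Big(\int_{-\infty}^xb_0\Big)(p\cdot\nabla b_1)\,\partial_x .$$
For the $x$-component of $p$, exchange the roles of $x$ and $u_1$.

Let $s\ll\sigma$. Choose a smooth radial function $\chi$ with values in $[1/N,1]$, equal to $1/N$ for $|y|\le s$ and to $1$ for $|y|\ge\sigma/2$, such that $|y|^k|D^k\chi|\le C/\log(1/s)$ for $k=1,2,3$. The field
$$W(y)=\Big(-x\big(\chi+\tfrac{u\cdot\nabla_u\chi}{d-3}\big),\ \tfrac u{d-3}(\chi+x\partial_x\chi),\ 0\Big)$$
is divergence-free, and $DW=\chi H_0+o(1)$ as $s\to0$. Define
$$Z_0(\tau,y)=\sum_i\Theta_{\dot\gamma_i}(y-\gamma_i),\qquad
Z_1(\tau,y)=\begin{cases}W(y-\gamma_i)&\text{if }|y-\gamma_i|\le\sigma,\\
H_0y-\sum_i\Theta_{H_0\gamma_i}(y-\gamma_i)&\text{elsewhere,}\end{cases}$$
and $Z=Z_0+\Lambda Z_1$. The field $Z$ is smooth, divergence-free and of period $1$ in $\tau$. It equals $\Lambda H_0y$ for $|y|\ge3/4$, and
\begin{equation}\label{inner}
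Z=\dot\gamma_i+\tfrac\Lambda NH_0(y-\gamma_i)\qquad\text{for }|y-\gamma_i|\le s .
\end{equation}

Note that $H_0\gamma_i=O(\kappa)$, and that $DZ_0=0$ on the balls $B(\gamma_i,\sigma)$. Fix $\kappa$ small and then $\Lambda$ large. For all small $s$ we get $|DZ-\Lambda\tilde\chi H_0|\le\Lambda\tilde\chi/4$, where $\tilde\chi=\chi(y-\gamma_i)$ on $B(\gamma_i,\sigma)$ and $\tilde\chi=1$ elsewhere.

\subsection{Proof of Proposition~\ref{P1}}

A trace-free linear field $By$ is the divergence of the antisymmetric matrix $(By\otimes y-y\otimes By)/d$. Interpolate between the matrices of $\Lambda H_0$ and of $H$, using a cut-off that varies slowly with $\log|y|$. This gives a smooth divergence-free field $V_*$, equal to $\Lambda H_0y$ for $|y|\le2$ and to $Hy$ for $|y|\ge R$. At each point $|DV_*-qH'|\le q/4$, for some $H'\in\mathcal H$ and some $q$ between $\lambda$ and $\Lambda$.

Given a small $\alpha$, put
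$$s=N^{-1/\alpha},\qquad\rho_j=s^j,\qquad P_j=N^j=\rho_j^{-\alpha},\qquad c_j(t)=\sum_{i<j}\rho_i\,\gamma(t/P_{i+1}).$$
The curve $c_j$ has period $P_j$. Let $\T_j(t)$ be the union of the closed balls $B(c_j(t+a),\rho_j)$, for $a$ modulo $P_j$. These balls are disjoint. Each contains $N$ balls of $\T_{j+1}(t)$, centred on its rescaled strands. Let $K=\bigcap\T_j$; it has measure zero.

On the ball $B(c_j(t+a),\rho_j)$ define
$$V_j(t,y)=\frac{\rho_j}{P_j}\,(Z-\Lambda H_0)\Big(\frac{t+a}{P_j},\ \frac{y-c_j(t+a)}{\rho_j}\Big),$$
and let $V_j=0$ off $\T_j$. Put $V=V_*+\sum_{j\ge0}V_j$.

The derivatives of $V_j$ in $(t,y)$ of order $k\le2$ are at most $C(s)\rho_j^{1+\alpha-k}$. So $V$ is $C^{1+\alpha}$. By~\eqref{inner} and induction, on $\T_j\setminus\T_{j+1}$ the field $V$ is $\dot c_j$ plus the rescaled copy of $Z$. Put $q=\Lambda\tilde\chi/P_j$ there, and $q=0$ on $K$. Then $|DV-qH'|\le q/4$ everywhere, with $H'\in\mathcal H$.

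The curves $c_\infty(t+a)$, $a\in\mathbb Z$, are orbits, and they are dense in $K$. So $K$ is invariant, and $DV=0$ on $K$. This proves Proposition~\ref{P1}.

\medskip
From now on, constants $C$ and $c$ may depend on $H,N,\kappa,\Lambda$. They do not depend on $s$, on the levels or on the orbit, and $s$ is small in terms of them. We record four properties.

\begin{itemize}
\item[(V1)] $|DV|\le2q$. If $\dot v=Bv$ and $|B-DV|\le q/8$, then $\frac d{dt}Q(v)+qQ(v)\ge\frac q4|v|^2$.
\item[(V2)] $q\le\Lambda/P_j$ on $\T_j$, and $q\ge c/P_j$ off $\T_j$.
\item[(V3)] $|DV(t,y)-DV(t,y')|\le C|y-y'|^\alpha$.
\item[(V4)] $V^z=V_*^z+\sum_jT_j$, where $T_j$ is the rescaled $z$-component of $Z_0$. The field $T_j$ is supported within $\frac34\rho_j$ of the centres of $\T_j$, it is constant on each ball of $\T_{j+1}$, and $|D^kT_j|\le C\rho_j^{1-k}/P_j$ for $k\le2$.
\end{itemize}

Only the uniformity in (V3) needs a comment. Let $\rho_{j+1}<|y-y'|\le\rho_j$, with $j\ge2$. If the segment $[y,y']$ meets $\T_{j-1}$, then it lies in $\T_{j-2}$ and (V2) applies. Otherwise use the bound $|D^2V|\le C/(P_i\rho_{i+1})$ on $\T_i\setminus\T_{i+1}$, for $i\le j-2$.

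\section{Rigidity lemmas}\label{rigid}

Fix a solution $y(t)$ of~\eqref{eq}, with $\varepsilon\le s^3$. Its integer time translates are solutions too. Differences between two solutions are taken in the fibre and lifted continuously in $t$.

We write the estimates for flows. For jumps, each integral involving $e$ becomes a sum over integer times. Such a sum is bounded by the corresponding integral over the adjacent unit intervals, so the estimates are the same.

Put $\beta=s^{3/2}$ and let $s^2\le b\le\beta$. An interval $I$ is \emph{$(b,k)$-quiet} if $|I|\ge P_k$ and, for each $j\le k$, the orbit spends time at most $bP_j$ outside $\T_j$ during every subinterval of length $P_j$.

Fix such an interval, with $k\ge5$. Let $G(t,t')$ be the transition matrix of
\begin{equation}\label{B}
B(t)=De(t,y(t))+\mathbf 1_{\{y(t)\notin\T_k\}}\,DV(t,y(t)).
\end{equation}
This is the linearized equation with the contribution of the innermost tubes left out. Our aim is to show that $G$ is usually close to the identity. The function
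$$\dd(t,t')=\log\big(1+\max|G(t,t')^{\pm1}-I|\big)$$
is a pseudometric on the interval.

Put $\hat b=b\log(1/s)$. If $W\subset I$ is an interval with $|W|\le CP_l$, $l\le k$, then
\begin{equation}\label{log}
\int_W\min(q,1/P_l)\,\mathbf 1_{\{y\notin\T_k\}}\,dt\le C\hat b .
\end{equation}
Indeed, the times outside $\T_l$ contribute $Cb$, and the times in $\T_i\setminus\T_{i+1}$, $i\ge l$, contribute $C\min(N^{l-i},b)$. In particular $\dd\le C\hat b$ on intervals of bounded length.

\subsection{Oscillation}

A \emph{$\delta$-core} of an interval is a subset of relative measure at least $1-\delta$ and of $\dd$-diameter at most $\delta$. Let $\delta\le s^{7/5}$.

\begin{lemma}\label{JN}
Suppose that $\dd\le\delta$ on unit intervals, and that for each $i\le l$ all subintervals of $I$ of length $P_i$ have $\delta$-cores. Let $W\subset I$ be an interval with $P_l\le|W|\le CP_l$. Then for all $t_0\in W$ outside a set of relative measure $C\delta$,
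\begin{equation}\label{tail}
|\{t\in W:\dd(t,t_0)>C\nu\delta\}|\le(C\delta)^\nu|W|,\qquad\nu=1,2,\dots
\end{equation}
\end{lemma}

\begin{proof}
Let $|W|=P_l$. Subdivide $W$ $N$-adically down to unit intervals, and choose $t_J$ in the core of each interval $J$. The cores of a parent and a child meet, so their chosen points are within $2\delta$.

Consider the maximal $J$ with $\dd(t_J,t_W)>2\delta$. Their cores miss the core of $W$, so their total length is at most $2\delta|W|$. They satisfy $\dd(t_J,t_W)\le4\delta$, and outside them $\dd(\cdot,t_W)\le3\delta$. Repeating the argument in each $J$ gives~\eqref{tail}. For longer $W$, use a bounded chain of overlapping intervals.
\end{proof}

We then call $W$ \emph{regular} and $t_0$ \emph{central}, and we write $G(t)=G(t,t_0)$ and $E(t)=G(t)^{-1}-I$. A time is \emph{tame} if $\dd(t,t_0)\le s^{5/4}$, and \emph{wild} otherwise. By~\eqref{tail}, the wild times have relative measure at most $s^{10}$, even when weighted by $e^{10\dd}$. Their contribution to the integrals below is negligible for this reason. We cannot avoid them, since we have no uniform bound on $G$.

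\subsection{Comparing two laps}

Given an integer $a$, called the \emph{address}, put $c(t)=c_\infty(t+a)$. A time $t$ is \emph{$j$-attached} if $|y(t)-c_j(t+a)|\le\rho_j$. At such a time, (V2) gives
\begin{equation}\label{att}
y(t)=c(t)+O(\rho_j),\qquad V(t,y(t))=\dot c(t)+O(\rho_j/P_j).
\end{equation}

Fix a level $l<k$ and an integer $m$ with $|m|\le N$. Put
$$\Delta_m(t)=y(t+mP_l)-y(t),\qquad D_m(t)=c(t+mP_l)-c(t),\qquad H_m=G^{-1}\Delta_m .$$
With $\tau=(t+a)/P_l$ we have
\begin{equation}\label{D}
D_m=\rho_l\big(\gamma_m(\tau)-\gamma_0(\tau)+O(s)\big),\qquad\dot D_m=\frac{\rho_l}{P_l}\big(\dot\gamma_m(\tau)-\dot\gamma_0(\tau)+O(s)\big).
\end{equation}

\begin{lemma}\label{laps}
Let the interval $W$ lie in a regular interval of length at most $CP_l$, and let $W+mP_l\subset I$. Let $\nu\in\{1,2\}$. Let $W_0\subset W$ contain a central time $t_0$, and consist of tame times $t$ such that $t$ and $t+mP_l$ are $(l+\nu)$-attached. Suppose that $|W\setminus W_0|\le\vartheta P_l$ with $\vartheta\le s^{5/4}$, and put
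$$\mathfrak e=\hat b+\vartheta+P_l^{-1}\int_{W_0}|E|=O(s^{5/4}).$$
Then, for all $t\in W$,
\begin{align}
H_m(t)-H_m(t_0)&=\int_{t_0}^t\mathbf 1_{W_0}\big(V(t',y(t'+mP_l))-V(t',y(t'))\big)dt'+O(\mathfrak e\rho_l),\label{L1}\\
H_m(t)&=D_m(t)+O\big((\mathfrak e+s^\nu)\rho_l\big).\label{L2}
\end{align}
\end{lemma}

\begin{proof}
Write $\dot\Delta_m=B\Delta_m+R_m$, so that $\dot H_m=G^{-1}R_m$. Here
\begin{equation}\label{R}
R_m=V(t,y+\Delta_m)-V(t,y)-\mathbf 1_{\{y\notin\T_k\}}DV(t,y)\Delta_m+O(\varepsilon|\Delta_m|^{1+\alpha}).
\end{equation}
As long as $|H_m|\le3\rho_l$, properties (V2) and (V3) give $|R_m|\le Ce^{2\dd}\rho_l/P_l$.

So the times outside $W_0$ contribute $O((\vartheta+s^{10})\rho_l)$. On $W_0$, replacing $G^{-1}$ by $I$ costs $O(\mathfrak e\rho_l)$, and the term with $DV$ contributes $O(\hat b\rho_l)$ by~\eqref{log}. This gives~\eqref{L1}, and~\eqref{L2} follows from~\eqref{att}. Since $|D_m|\le2\rho_l$, formula~\eqref{L2} shows that the bound $|H_m|\le3\rho_l$ is never violated.
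\end{proof}

We shall often need $N$ consecutive values of $m$, including $0$, such that all the intervals $W+mP_l$ lie in a given long interval. They are found by moving away from its nearer end. The relations~\eqref{orth} hold for any $N$ consecutive indices.

\subsection{A quiet orbit follows an orbit of $K$}

\begin{lemma}\label{main}
There is an address $a$, and there are constants $C_1',C_2'$, such that:
\begin{enumerate}
\item[(i)] for $j\le k-1$, in every subinterval of $I$ of length $P_j$, the times that are not $j$-attached have measure at most $C_1'bP_j$;
\item[(ii)] for $l\le k-3$, every subinterval of $I$ of length $P_l$ has a $C_2'\hat b$-core.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$, statement (i) is part of quietness. It also holds for $j=1$. Indeed, the speed near $\T_0$ is bounded, so a passage between two balls of $\T_1$ takes time at least $c$, and quietness forbids this.

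Let $1\le j\le k-2$, and assume (i) up to level $j$ and (ii) up to level $j-2$. By Lemma~\ref{JN}, or by~\eqref{log} when $j\le2$, subintervals of length at most $CP_{j+1}$ are regular. We prove (i) for $j+1$ and (ii) for $j-1$. The constants obtained at the end of Steps 2 and 3 will not grow with $j$.

\medskip
\emph{Step 1: the next digit of the address.} Put $p=P_{j-1}$, and let $W\subset I$ have length $(N^2+2)p$. Apply Lemma~\ref{laps} with $l=j-1$, $m=1$ and $\nu=1$. In the definition of $W_0$, require also that $y(t)$ and $y(t+p)$ lie in $\T_{j+1}$. Then $\vartheta\le Cb$.

Put $w(t)=(y(t)-c_j(t+a))/\rho_j$. If $t$ is $j$-attached and $y(t)\in\T_{j+1}$, then $w(t)$ is within $s$ of one strand $\gamma_{i(t)}((t+a)/P_j)$. At such times put
$$\varphi(t)=\frac{P_j}{\rho_j}\big(V(t,y(t))-\dot c_j(t+a)\big),$$
and at other times put $\varphi=0$. By~\eqref{sep} and~\eqref{inner}, $|\varphi|\le2c_1/N$. Since $s^{5/4}\rho_{j-1}=s^{1/4}\rho_j$, formula~\eqref{L1} gives a constant vector $w_*$ such that
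\begin{equation}\label{w}
w(t+p)-w(t)=w_*+\frac1{P_j}\int_t^{t+p}\varphi+O(s^{1/4}),\qquad t\in W_0 .
\end{equation}
The middle term is at most $2c_1/N^2$.

Call a time $t$ in the first subinterval of length $p$ \emph{perfect} if $t+\nu p\in W_0$ for $0\le\nu\le N^2$. All but a fraction $Cb$ of these times are perfect. Sum~\eqref{w} along a perfect progression and use $|w|\le1$. We get $|w_*|\le c_3/N^2$, where $c_3$ denotes constants depending only on $d$. So $w$ moves by at most $c_3/N^2$ in each step, and so does each strand. The strands are $c_2/N$ apart. As $N$ is large, $i(t)$ is constant along the progression.

Now subtract the sums of~\eqref{w} along two perfect progressions, with indices $i$ and $i'$. The terms $w_*$ cancel. The integrals cancel, except over two intervals of length at most $p$. Hence $\gamma_i-\gamma_{i'}$ stays within $c_3/N^2$ of a constant at $N^2$ equally spaced points of a full period. Its mean over these points is zero. So $|\gamma_i-\gamma_{i'}|\le c_3/N^2$ there, which forces $i=i'$.

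Overlapping intervals $W$ give the same index $i$. Replace $a$ by $a+iP_j$; this does not affect the lower levels. Then (i) holds at level $j+1$, but with a constant that depends on $C_1'$.

\medskip
\emph{Step 2: restoring the constant.} Let $W\subset I$ have length $3P_{j+1}$, and put $\zeta=y-c$. Let $W_*$ consist of the wild times of $W$, together with the times where the Hardy--Littlewood maximal function of their indicator exceeds $1/4$. Then $|W_*|\le Cs^{10}|W|$.

Let $t\in W\setminus W_*$ and $l\le j$. Choose an interval of length $P_l$ containing $t$, and $N$ consecutive translates of it in $W$. In this interval we can choose the central time of Lemma~\ref{laps} to be tame for $W$. Then $G(t,t_0)=I+O(s^{5/4})$, and~\eqref{L2} gives
\begin{equation}\label{per}
|\zeta(t+mP_l)-\zeta(t)|\le\sigma\rho_l/10
\end{equation}
for these $N$ values of $m$.

Suppose that $\sigma\rho_l\le|\zeta(t)|<\sigma\rho_{l-1}$, with no upper bound if $l=0$. We claim that $y(t+mP_l)\notin\T_{l+1}$ for one of these $m$. If $l=0$ and $y(t)\notin\T_0$, take $m=0$. Otherwise choose $m$ to maximize $\langle\gamma_m,\zeta(t)\rangle$. By~\eqref{per}, the point $y(t+mP_l)$ lies beyond all the balls of $\T_{l+1}$ in its own ball of $\T_l$, in the direction $\zeta(t)$. It is also too close to its own ball of $\T_l$ to be in another one. This proves the claim.

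By~\eqref{per} again, a given time arises as $t+mP_l$ for at most three values of $l$, and for at most $2N$ values of $m$ each. Therefore
$$|\{t\in W\setminus W_*:|\zeta(t)|\ge\sigma\rho_j\}|\le6N\,|\{t\in W:y(t)\notin\T_{j+1}\}|\le18NbP_{j+1}.$$
If $|\zeta(t)|<\sigma\rho_j$ and $y(t)\in\T_{j+1}$, then $t$ is $(j+1)$-attached. So (i) holds at level $j+1$ with $C_1'=18N+4$.

\medskip
\emph{Step 3: cores.} Let $l=j-1$, and let $W$ have length $P_l/L$, where $L$ is a large constant. Let $W_0$ be the set of tame times at which $N$ consecutive laps are all $(l+2)$-attached. Then $\vartheta\le Cb$, with $C$ depending on $C_1'$ but not on $C_2'$.

Put $\delta_W=\sup_{W_0}|E|$. On $W_0$ we have $\Delta_m=D_m+O(s^2\rho_l)$. So~\eqref{L2} gives
$$|ED_m|\le C(\hat b+\delta_W/L)\rho_l\qquad\text{on }W_0 .$$
By~\eqref{D} the vectors $D_m/\rho_l$ span $\R^d$ uniformly. Hence $\delta_W\le C(\hat b+\delta_W/L)$, and for $L$ large $\delta_W\le C\hat b$. A chain of $2L$ overlapping intervals gives (ii), with a constant that does not depend on the previous value of $C_2'$.
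\end{proof}

\subsection{Quietness improves itself}

An orbit can leave the tubes briefly and come back, and the previous lemma loses an amount proportional to the time spent outside. The next lemma shows that this time is much smaller than assumed. The reason is that the laps fall behind the strands while they are outside the tubes, and by~\eqref{orth} no affine field can make up for this.

\begin{lemma}\label{improve}
A $(\beta,k)$-quiet interval is $(Cs^2,k-5)$-quiet.
\end{lemma}

\begin{proof}
At level $0$ the orbit never leaves $\T_0$, because leaving it would take time at least $c$ outside $\T_1$. Let $1\le i\le k-5$. Apply Lemma~\ref{main} with $b=\beta$ and with $i+5$ in place of $k$. Write $\rho=\rho_i$ and $P=P_i$.

\medskip
\emph{Intervals away from the ends.} Let $W'$ have length $P$ and lie at distance at least $2P$ from the ends of $I$. Work in its $P$-neighbourhood, with $N$ consecutive laps $y_m(t)=y(t+mP)$. Call a time \emph{good} if it is tame, all the laps are $(i+2)$-attached, and $y(t)\in\T_{i+5}$. The other times have measure at most $C\beta P$. Choose good times $t_0<t_1$ enclosing $W'$, with $t_0$ central. With $\omega_m=\omega_m((t+a)/P)$, put
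$$S(t)=\sum_m\langle H_m-D_m,\omega_m\rangle ,\qquad
\dot S=\sum_m\langle G^{-1}R_m-\dot D_m,\omega_m\rangle+\sum_m\langle H_m-D_m,\dot\omega_m\rangle .$$

At good times, $H_m-D_m=ED_m+O(s^2\rho)$ and $R_m=\dot D_m+O(s^2\rho/P)$. By~\eqref{D}, \eqref{orth} and the derivative of~\eqref{orth}, the terms linear in $E$ cancel, up to a relative error $O(s)$. Since $|E|\le2s^{5/4}$,
$$S=O(s^2\rho),\qquad\dot S=O(s^2\rho/P)\qquad\text{at good times}.$$

Consider a tame time that is not good. By~\eqref{L2}, $H_m-D_m$ and $\Delta_m-D_m$ are $O(s\rho)$. We insert (V4) in~\eqref{R}. The fields $T_l$ with $l>i$ have size $O(s\rho/P)$. The field $V_*^z+\sum_{l<i}T_l$ has Taylor remainder $O(s\rho/P)$ at scale $\rho$, and its derivative vanishes on $\T_i$. Hence
$$R_m^z=T_i(t,y_m)+r_0+L_0\Delta_m+O(s\rho/P),$$
where $r_0$ and $L_0$ do not depend on $m$, and $|L_0|\le C/P$. Using~\eqref{orth} we get
$$\dot S=-\Phi+O(s\rho/P),\qquad\Phi:=\Omega\rho/P-\sum_m\langle T_i(t,y_m),\omega_m\rangle .$$

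The points $y_m$ are at least $9\sigma\rho$ apart, and they meet at most one ball of $\T_i$. So each bump $\Theta$ of that ball contains at most one of them. The $z$-component of the $m'$-th bump has norm at most $|\omega_{m'}(\tau')|\rho/P$, where $\tau'$ is the phase of that ball. Since $\sum|\omega_{m'}(\tau')|^2=\Omega$ for every $\tau'$, the Cauchy--Schwarz inequality gives $\Phi\ge0$. It also gives $\Phi\ge c\rho/P$ if $y(t)\notin\operatorname{supp}T_i$.

Integrate $\dot S$ from $t_0$ to $t_1$, and note that $\beta s\le s^2$. We find that during $W'$ the orbit spends time at most $Cs^2P$ outside $\operatorname{supp}T_i$.

\medskip
\emph{Arbitrary intervals.} Let $W\subset I$ have length $P$. Put $W'=W\pm P_{i+1}$, shifting towards the middle of $I$. Lemma~\ref{laps} at level $i+1$ gives $|y(t\pm P_{i+1})-y(t)|\le C\rho_{i+1}<\rho/4$ at all tame times $t\in W$. By (V4), if $t$ is tame and $y(t)\notin\T_i$, then $y(t\pm P_{i+1})\notin\operatorname{supp}T_i$. The bound for $W'$ now gives the bound for $W$.
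\end{proof}

\section{Proof of Proposition~\ref{P2}}\label{cones}

\subsection{The time scale of an orbit}

Call an interval \emph{quiet} if, for every $j\ge0$, the orbit spends time at most $\beta P_j$ outside $\T_j$ during each subinterval of length at most $P_j$. Let $\ell(t)$ be the supremum of the $r$ such that $[t-r,t+r]$ is quiet. Then $\ell\ge\beta/2$, with equality at outer times. Along an orbit, $\ell$ is either identically infinite, or finite and $1$-Lipschitz. It is upper semicontinuous as a function of the initial point.

An orbit with $\ell=\infty$ spends a fraction at least $1-\beta$ of its time in each $\T_j$. The measure of $\T_j$ tends to zero. So these orbits form a null set, and we assume from now on that $\ell$ is finite.

Put $I_t=[t-\ell(t),t+\ell(t)]$. By maximality, there is a level $j$ such that the orbit spends time exactly $\beta P_j$ outside $\T_j$ during some subinterval of $I_t$. By Lemma~\ref{improve}, this cannot happen at the low levels. Thus
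\begin{equation}\label{trig}
|\{t'\in I_t:y(t')\notin\T_j\}|\ge\beta P_j\qquad\text{for some }j\text{ with }P_j\ge c\,\ell(t).
\end{equation}

\subsection{One step}

Put $\delta=Cs^2\log(1/s)$. Suppose first that $P_k\le|I_t|<P_{k+1}$ with $k\ge10$. By Lemma~\ref{improve}, $I_t$ is $(Cs^2,k-5)$-quiet. Apply Lemmas~\ref{main} and~\ref{JN} with these parameters. They show that $I_t$ satisfies~\eqref{tail}, for the matrix $G$ defined by~\eqref{B} with $\T_{k-5}$ in place of $\T_k$. Call a time \emph{near} if $y\in\T_{k-5}$. The other times of $I_t$ have measure at most $Cs^2\ell(t)$. Call a time \emph{exceptional} if $\dd(\cdot,t_0)>C\delta$. The exceptional times have relative measure at most $C\delta$.

If instead $|I_t|<P_{10}$, let $G$ be the transition matrix of $De$, and call all times near. In this case no time is exceptional.

Let $v$ solve the full linearized equation, and put $w=G^{-1}v$. Then
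$$\dot w=\mathbf 1_{\rm near}\,G^{-1}DV\,G\,w .$$
At tame times (V1) applies to this equation, and the wild times contribute a negligible error. For $t_1<t_2$ in $I_t$ put $a=\int_{t_1}^{t_2}q\,\mathbf 1_{\rm near}$. By (V2), $a\le C$. Integrating (V1), and returning to $v$ at non-exceptional times $t_1,t_2$, we get
\begin{equation}\label{step}
e^aQ(v(t_2))-Q(v(t_1))\ge(ca-C\delta)|v(t_1)|^2,\qquad\Big|\log\frac{|v(t_2)|}{|v(t_1)|}\Big|\le C(a+\delta).
\end{equation}
The same inequalities hold for $w$ between any two times of $I_t$.

Take the sequence of times given by $t^*_{i+1}=t^*_i+\ell(t^*_i)/4$, $i\in\mathbb Z$. The middle halves of the intervals $I_{t_i^*}$ cover $\R$ with bounded overlap. Remove from each of them its exceptional times, and call the remaining set $\G$. It has three properties.

\begin{itemize}
\item It contains all outer times.
\item It has relative measure at least $1-C\delta$ in every interval that contains a point $t$ and has length at least $\ell(t)/100$.
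\item If $t_1<t_2$ are in $\G$ and $t_2-t_1\le\ell(t_1)/10$, then both lie in one middle half, so~\eqref{step} holds.
\end{itemize}

\subsection{Many steps}

Any two times of $\G$ can be joined by a chain in $\G$ whose steps have length between $\ell/40$ and $\ell/20$, except for one shorter step at the end. We claim that any $n_0=C\log(1/s)$ consecutive full steps have
\begin{equation}\label{gain}
\sum a\ge c\beta .
\end{equation}

Let $t$ be the middle point of these steps, and take $j$ as in~\eqref{trig}. Since $\ell$ is $1$-Lipschitz, each step reduces the distance to the ends of $I_t$ by a fixed factor. So the steps cover $I_t$, except for two end pieces of length $\beta P_j/8$. In the steps that meet $I_t$, the times that are not near have total measure at most $Cs^2\ell(t)\ll\beta P_j$. Hence a set of near times of measure $\beta P_j/2$ is spent outside $\T_j$. There $q\ge c/P_j$, and~\eqref{gain} follows.

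Cut the chain into minimal \emph{blocks} of consecutive steps satisfying~\eqref{gain}, and a remainder. In a block $\sum a\le C$, so $|v|$ changes by a bounded factor. The errors in~\eqref{step} add up to $O(n_0\delta)=O(s^2\log^2(1/s))$, which is much smaller than $\beta$. Thus, for a block $[t_1,t_2]$,
$$e^{\sum a}\,Q(v(t_2))-Q(v(t_1))\ge c\beta\,|v(t_1)|^2 .$$
Along the remainder, the left side is at least $-o(\beta)|v(t_1)|^2$.

Cutting from the left, we see that $Q(v(t))\ge0$ implies $Q(v(t'))\ge-o(1)|v(t')|^2$, for all $t<t'$ in $\G$. This proves~(a).

Now cut from the right. Let $t<t'$ be in $\G$, with $Q(v(t'))\le0$ and $\xi(t')>0$. Then
\begin{equation}\label{back}
|\eta(t)|\le\tfrac32\,\xi(t),\qquad|v(t)|\ge c'\exp\Big(c'\int_t^{t'}\frac{d\tau}{\ell(\tau)}\Big)|v(t')|,
\end{equation}
where $c'>0$ depends on $s$. Moreover $Q(v(t))\le-c\beta|v(t)|^2$ as soon as the chain contains a block. The sign of $\xi$ is preserved because, within each step, $w$ is continuous and $Q(w)\le o(1)|w|^2$.

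Since $\ell$ is Lipschitz, the integral in~\eqref{back} diverges as $t\to-\infty$. At times outside $\G$, the component $\xi$ may be negative. However, $v=Gw$, and $|G-I|$ has mean $O(\delta)$ on each step. So the mean of $\xi$ over a full step is at least $c|v|$, with $v$ taken at an end of the step. The integral of $\xi$ over part of a step is at least $-C\delta\ell|v|$. Consecutive steps have comparable $\ell$ and $|v|$. Therefore
\begin{equation}\label{ces}
\frac1T\int_{t'-T}^{t'}\xi(t)\,dt\longrightarrow+\infty\qquad(T\to\infty),
\end{equation}
and the integral is always at least $-C\ell(t')|v(t')|$.

\subsection{Proof of (b)}

For almost every $p$, and for $p=p_g$, the function $1/\ell$ has a positive time average along the orbit. Pull back the vector $(1,0)$ from times of $\G$ tending to $+\infty$, normalize at time $0$, and take a limit $v$. At all times of $\G$ it satisfies $\xi>0$ and $Q(v)\le-c\beta|v|^2$. By~\eqref{back} it has a negative Lyapunov exponent. So it is tangent to a short $C^1$ arc in the local Pesin stable manifold of $p$.

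Fix $T_0\ge\ell(0)$. The set $\G$ fills most of $[-T_0,0]$. If the arc is short enough, the same is true of the set $\G(p')$ of each of its points $p'$, by semicontinuity of $\ell$. By continuity on the compact interval $[-T_0,0]$, there is then a time of $\G(p')$ in this interval at which the tangent vector of the arc has $Q<0$ and $\xi>0$.

So~\eqref{back} and~\eqref{ces} hold for the tangent vector at every $p'$. The first gives the cone condition in~(b), because outer times belong to $\G(p')$. Integrate the second along the arc and apply Fatou's lemma. We find that the difference between the $x$-coordinates of the two lifted endpoints is unbounded as $t\to-\infty$. Hence the backward iterates of the arc have unbounded diameter. This completes the proof of Proposition~\ref{P2}.\qed

\end{document}
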